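# Tame fundamental groups of small affine curves in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every curve over an algebraically closed field of characteristic $p>0$ has a dense open subset, with complement of size bounded in terms of $p$ and the genus, all of whose non-empty open subsets are determined by their tame fundamental groups. These groups also detect specialisation in moduli. This proves the weak Isom-version and Hom-version conjectures Zariski locally, in every genus, at closed and non-closed moduli points.

**Contents**

§0. Introduction
§1. Review of Frobenius Maps and Locally Exact Differentials
§2. A Comparison Theorem for Frobenius Maps
§3. Curves with a Given Tame Fundamental Group
§4. Proof of the Main Theorems

## §0. Introduction

Let $X$ be a proper smooth connected curve of genus $g$ over an algebraically closed field $k$ of characteristic $p>0$. Let $U=X-D$, where $D$ consists of $n$ points and $2g-2+n>0$. We call $(g,n)$ the type of $U$, and write $[U]$ for its point in the coarse moduli space $\mathcal M_{g,[n]}$ over $\mathbb F_p$. The tame fundamental group $\pi_1^t(U)$ is finitely generated and depends only on $[U]$. If $[U']$ lies in the closure of $[U]$, there is a surjective specialisation homomorphism $\pi_1^t(U)\to\pi_1^t(U')$ (cf. [SGA1]). Work begun by Raynaud and by Pop and Saïdi led to the following results on the variation of this group.

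**Theorem A.** (i) (Tamagawa [T3].) *Only finitely many closed points of $\mathcal M_{g,[n]}$ have a given tame fundamental group.*

(ii) (Saïdi–Tamagawa [ST], Theorem 3.12.) *The tame fundamental group is not constant in a non-isotrivial family of hyperbolic curves.*

These results are evidence for a positive answer to the following question.

**Question.** Let $U$ and $U'$ have the same type.

(Isom) If $\pi_1^t(U)\simeq\pi_1^t(U')$, is $[U]=[U']$?

(Hom) If there is an open continuous homomorphism $\pi_1^t(U)\to\pi_1^t(U')$, does $[U']$ lie in the closure of $[U]$?

The first statement is Tamagawa's weak Isom-version conjecture ([T1], Conjecture 2.2). The second is the weak Hom-version conjecture of [HYZ]. The closest earlier result is the following.

**Theorem B** ([T2], Theorem 0.2; [HYZ], Theorem 1.1). *Both statements hold if $g=0$ and $[U]$ is a closed point.*

The one-dimensional moduli spaces have also been treated (cf. [Sa], [Y1], and the introduction of [HYZ]). We know of no published non-trivial case with $g\ge2$. Our main result covers all genera and all algebraically closed base fields (cf. Theorem 3.2 and Corollary 3.4).

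**Theorem C.** *Let $d\ge1$, and let $q$ be an even power of $p$ with $\sqrt q\ge5000\,p\,d^3(g+d)$. Suppose that $U$ carries a non-constant regular function of degree at most $d$ which takes no value in $\mathbb F_q$. Then* (Isom) *and* (Hom) *hold for $U$ and every $U'$.*

The hypothesis passes to open subsets of $U$, whatever the number and position of the points removed. This gives the following (cf. Corollary 3.5).

**Theorem D.** *Every closed point of $X$ has an open neighbourhood $U_0$, whose complement has size bounded in terms of $p$ and $g$, such that* (Isom) *and* (Hom) *hold for every non-empty open $U\subset U_0$.*

We do not prove the conjectures for proper curves or for arbitrary affine curves.

As in the work of Raynaud [R] and Tamagawa [T2], we extract information from generalised Hasse–Witt invariants of cyclic covers. We show that a surjection of fundamental groups transports the injectivity of certain Frobenius maps from the target curve to the source curve. On a suitable Kummer cover, the kernel of such a map is a space of polynomials in two variables whose coefficients are exact differentials. Vanishing conditions on these polynomials can express any algebraic relation among the values of certain rational functions on the curve. All these relations therefore pass to the target, and this produces a specialisation.

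In §1 we collect facts on Frobenius maps. In §2 we prove the transport statement. In §3 we state the main theorems, and in §4 we prove them.

## §1. Review of Frobenius Maps and Locally Exact Differentials

Put $\mathbb F=\overline{\mathbb F}_p$. The letters $q,q_0,q_1,q_2,Q$ denote powers of $p$. In this section $Z$ is a proper smooth connected curve of genus $g_Z$ over an algebraically closed field $k$ of characteristic $p$. For a divisor $E$ we write
$$H^0(E)=H^0(Z,\mathcal O(E)),\qquad V(E)=H^1(Z,\mathcal O(-E)).$$
The space $V(E)$ is dual to $H^0(K_Z+E)$, and has dimension $g_Z-1+\deg E$ if $\deg E>0$. Each $w\in H^0(qA-B)$ gives a $q$-linear map $V(A)\to V(B)$, $\xi\mapsto w\xi^q$.

A rational differential is **exact** if it is the differential of a rational function, or equivalently if the Cartier operator kills it. Exactness can be tested after a separable pull-back. The order of a non-zero exact differential at a point is never congruent to $-1$ modulo $p$.

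**Lemma 1.1.** *Let $\deg B>0$ and $A=\lceil B/p\rceil$. The kernel of $V(A)\to V(B)$, $\xi\mapsto\xi^p$, is identified with the group of exact differentials $\omega$ such that $\operatorname{ord}_x\omega\ge B_x-1$ for all $x$. In particular, $V(E)\to V(qE)$ is injective for all $q$ if $\deg E>2g_Z-2\ge0$.*

*Proof.* Take the cohomology of the sequence of abelian sheaves $0\to\mathcal O(-A)\to\mathcal O(-B)\to d\mathcal O(-B)\to0$. For $B=pE$ the kernel is contained in $H^0(K_Z-pE)$. ∎

**Lemma 1.2.** *Let $\deg M=2g_Z+2$, and let $W(M)$ be the space of exact differentials with divisor $\ge-pM$.*

(i) *$\dim W(M)=(p-1)(2g_Z+2)$.*

(ii) *$W(M)$ spans the exact differentials over $k(Z)^p$, and has no base point as a subsystem of $|K_Z+pM|$.*

(iii) *The ratios of its elements generate a field containing $k(Z)^p$.*

*Proof.* Let $\mathcal B$ be the sheaf of locally exact differentials [R], so that $W(M)=H^0(\mathcal B(M))$. The sequence $0\to\mathcal O(E)\to F_*\mathcal O(pE)\to\mathcal B(E)\to0$ shows that $\chi(\mathcal B(E))=(p-1)\deg E$, and that $H^1(\mathcal B(E))=0$ for $\deg E>2g_Z$. This proves (i). It also shows that $\mathcal B(M)$ is globally generated, which gives (ii).

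For (iii), take a point $x$ and $0\ne\omega\in H^0(\mathcal B(x))$. Then $W(M)\supset\omega\,H^0(M-x)^p$, and $M-x$ is very ample. ∎

The next lemma is an ampleness argument of a kind familiar from the work of Hartshorne and Gieseker.

**Lemma 1.3.** *Let $\deg B>2g_Z-2\ge0$, let $\xi_1,\dots,\xi_s\in V(B)$ be linearly independent, and let $E$ be any divisor. For all large $q$:*

(i) *the map $H^0(E)^s\to V(qB-E)$, $(a_i)\mapsto\sum a_i\xi_i^q$, is injective;*

(ii) *the map $H^0(qB-E)\to V(E)^s$, $w\mapsto(w\xi_i^q)_i$, is surjective.*

*Proof.* The $\xi_i^q$ define an extension $0\to\mathcal O(-qB)\to\mathcal E_q\to\mathcal O^s\to0$, which is an iterated Frobenius pull-back of $\mathcal E_1$. By Lemma 1.1 we have $H^0(\mathcal E_q)=0$.

A non-zero subsheaf of $\mathcal E_q$ of degree $\ge0$ would map isomorphically onto a degree $0$ subsheaf of $\mathcal O^s$. It would then be trivial and have a section. Hence $\mu_{\max}(\mathcal E_q)<0$.

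For large $q$ the Harder–Narasimhan quotients of $\mathcal E_q$ are strongly semistable ([L], Theorem 2.7). Therefore $\mu_{\max}(\mathcal E_q)\to-\infty$, and $H^0(\mathcal E_q(E))=0$ for large $q$. This gives (i). Statement (ii) is dual to (i) for $K_Z+E$. ∎

Finally, let $D_Z\subset Z$ be a finite set, whose points we call **cusps**. A divisor is **cuspidal** if it is supported on $D_Z$. A **Kummer pair** $(L,\delta)$ consists of a cuspidal $\mathbb Z_{(p)}$-divisor $\delta$ of degree $0$ and a class $L\in\operatorname{Pic}^0Z$ such that $L^N\simeq\mathcal O(-N\delta)$ for some $N$ prime to $p$ with $N\delta$ integral.

Such a pair defines a $\mu_N$-torsor on $Z-D_Z$, hence a character $\chi:\pi_1^t(Z-D_Z)\to\mathbb F^\times$. By Kummer theory, this identifies the group of Kummer pairs with the group of pairs $(\chi,\delta)$ in which $\delta$ modulo $\mathbb Z$ gives the local monodromy of $\chi$. For integral $\delta$, the pair $(\mathcal O(-\delta),\delta)$ has trivial character.

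## §2. A Comparison Theorem for Frobenius Maps

Let $U=X-D$ over $k$ and $U'=X'-D'$ over $\mathbb F$ have the same type $(g,n)$, with $n\ge3$. Let
$$\varphi:\pi_1^t(U)\to\pi_1^t(U')$$
be open and continuous. The prime-to-$p$ abelianisation of an open subgroup of index $i$ has rank $1+i(2g-2+n)$, so $\varphi$ is surjective. We use the following result, due to Tamagawa [T2] for isomorphisms.

**Theorem 2.1** ([Y1], Theorems 4.11 and 4.13; see also [Y2], 1.5.1, and [HYZ], §3). *The map $\varphi$ sends each inertia subgroup onto an inertia subgroup, and every inertia subgroup of $\pi_1^t(U')$ arises in this way. The resulting isomorphism between the groups of roots of unity of the two base fields comes from an isomorphism between their algebraic closures of $\mathbb F_p$.*

This isomorphism does not depend on the cusp, because the product relation is the only relation among the inertia subgroups in the abelianisation. We use it to regard $\mathbb F$ as a subfield of $k$.

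A tame Galois cover $Z'\to X'$, étale over $U'$, gives through $\varphi$ a cover $Z\to X$ with the same group. Every Galois cover of $U$ of degree prime to $p$ is obtained in this way. Theorem 2.1 gives equivariant bijections between the cusps of $Z$ and $Z'$, compatible with passage to further covers. In particular $g_Z=g_{Z'}$.

We identify cusps and cuspidal divisors on the two curves, and write $V'(E)$ for the cohomology on $Z'$. Since $\varphi$ is an isomorphism on prime-to-$p$ abelianisations, it induces an isomorphism $(L,\delta)\mapsto(L',\delta)$ between the groups of Kummer pairs of $Z$ and $Z'$.

**Lemma 2.2.** *Let $L^{Q-1}\simeq\mathcal O(-(Q-1)\delta)$, and let $A$ be a cuspidal divisor of positive degree with $\delta+A\ge0$. Let $\Phi$ be the $Q$-th power map $L(-A)\to L^Q(-QA)\subset L(-A)$, and define $\Phi'$ similarly on $Z'$. If $\Phi'$ is bijective on $H^1$, then so is $\Phi$.*

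*Proof.* Let $\mathcal F$ be the kernel of the surjection $1-\Phi$ of étale sheaves. Since $H^0(L(-A))=0$, the $\mathbb F_Q$-dimension of $H^1(Z,\mathcal F)$ is the rank of a high power of $\Phi$ on $H^1(L(-A))$.

Away from the cusps, $\mathcal F$ is the local system $\chi$ of $(L,\delta)$. If $j$ is the inclusion of this open set, then $j_*\chi/\mathcal F$ is a skyscraper sheaf. It has length one exactly at the cusps $x$ where $\delta_x+A_x$ is a positive integer. Tame inertia has order prime to $p$, so $H^i(Z,j_*\chi)=H^i(\pi_1^t,\chi)$ for $i=0,1$.

Thus $h^1(\mathcal F)-h^1(\pi_1^t,\chi)$ is the same on the two curves. Inflation along $\varphi$ is injective on $H^1$, so $h^1(\mathcal F)\ge h^1(\mathcal F')=g_Z-1+\deg A$. ∎

Now let $f:X\to\mathbb P^1$ be separable of degree $d$. Let $\pi:Z\to X$ be a connected Galois cover of degree prime to $p$, étale over $U$, with $g_Z\ge1$. Suppose that $Z$ is the normalisation of $X\times_{\mathbb P^1}T$, where $T\to\mathbb P^1$ is a cover **defined over $\mathbb F$**. Write $\psi:Z\to T_k$ for the projection.

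Let $C\subset T(\mathbb F)$ be a finite set such that $\psi^{-1}(C)$ consists of cusps, and such that $X$ and $T$ are étale over the image of $C$ in $\mathbb P^1$. Call a divisor **special** if some non-zero multiple of it is an integral combination of the $\pi^*x$ for $x\in D$ and the $\psi^*c$ for $c\in C$.

**Theorem 2.3.** *Let $A$ be cuspidal and $B$ special, with $q_0A\ge B$ and $\deg B>2g_Z-2$. Put $h=\dim V(A)$, and assume $\#C\ge5(d+2)h$. If the $q_0$-th power map $V'(A)\to V'(B)$ is injective, then so is*
$$H^1(Z,\pi^*L(-A))\to H^1(Z,\pi^*L^{q_0}(-B))$$
*for all $L$ in a non-empty open subset of $\operatorname{Pic}^0X$.*

We do not assume that $Z'$ maps to $T$. The proof completes the given injection to bijective endomorphisms of $V'(A)$, and then applies Lemma 2.2 to a suitable composite of them.

Let $\Lambda$ be the group of special divisors which are principal on $Z'$ and whose class on $Z$ lies in $\pi^*\operatorname{Pic}^0X$. Every special divisor of degree $0$ has a non-zero multiple in $\Lambda$. Indeed, adding and subtracting a fibre of $Z\to\mathbb P^1$ expresses a multiple of it as a sum of pull-backs of degree $0$ divisors from $X$ and $T$, and degree $0$ classes on the $\mathbb F$-curves $T$ and $Z'$ are torsion.

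Call a non-zero function on $Z'$ **admissible** if its divisor lies in $\Lambda$. If $E>0$ is special and $j$ is sufficiently divisible, then $\mathcal O_{Z'}(jB)$ has an admissible section whose zero divisor is a multiple of $E$.

The next two lemmas take place on $Z'$. They hold for every special $B$ of degree $>2g_Z-2$, and for $1\le s\le2h$. Let $R_j$ be the space of symmetric tensors in $H^0(jB)^{\otimes s}$. Let $R_j^{\rm adm}$ be the span of the $w^{\otimes s}$ with $w\in H^0(jB)$ admissible.

**Lemma 2.4.** *There are $j_0\ge1$, $a_0\ge0$ and $0\ne\gamma\in R_{a_0j_0}$ such that $\gamma R_{aj_0}\subset R^{\rm adm}_{(a+a_0)j_0}$ for all $a\ge0$.*

*Proof.* The ring $\bigoplus R_j$ is the section ring of an ample line bundle on $\operatorname{Sym}^sZ'$. Take $j_0$ sufficiently divisible. For each $c\in C$, the space $R_{j_0}^{\rm adm}$ contains a section vanishing exactly on the cycles which meet $\psi^{-1}(c)$. The same holds for $\pi^{-1}(x)$ with $x\in D$. As $\#C>s$, this system has no base point, and so defines a finite morphism $\sigma$. It suffices to show that $\sigma$ is birational onto its image, for then we may take $\gamma$ in the conductor of the subring generated by $R_{j_0}^{\rm adm}$.

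Choose $C_1\subset C$ with $s+2g_Z+1\le5h$ elements. Among the degree $0$ divisors supported on $C_1$, consider those which are principal on $T$ and whose pull-backs are principal on $Z'$. The quotient by this subgroup embeds in $\operatorname{Pic}^0T\times\operatorname{Pic}^0Z'$, so it is finite of $p$-rank at most $2g_Z$. Hence there are admissible functions $w_1,\dots,w_s$ whose divisors are supported on $\psi^{-1}(C_1)$ and are linearly independent modulo $p$.

The forms $dw_i/w_i$ are linearly independent, as their residues show. A non-zero combination of them has at most $2g_Z+5dh<\#(C-C_1)$ zeros.

Choose one point in each fibre of $f$ over the image of $C$. For $c\in C$, let $y_c$ be the unique cusp above $c$ and above a chosen point. By the last inequality there are $c_1,\dots,c_s\in C-C_1$ such that the matrix $\big((dw_i/w_i)(y_{c_l})\big)$ is invertible. Put $y=\sum y_{c_l}$.

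A cycle with the same image under $\sigma$ as $y$ meets the same fibres $\psi^{-1}(c)$ and $\pi^{-1}(x)$, and therefore equals $y$. Moreover, for $j_0$ sufficiently divisible, each $w_i^{\otimes s}$ is a ratio of elements of $R^{\rm adm}_{j_0}$ which do not vanish at $y$. The differentials of these functions at $y$ are independent, so $\sigma$ is unramified at $y$. Thus $\sigma$ is birational onto its image. ∎

**Lemma 2.5.** *Let $\xi_1,\dots,\xi_s\in V'(B)$ be linearly independent, and let $\Psi$ be a non-zero multilinear form on $V'(A)^s$. For every large $q$ there is an admissible $w\in H^0(qB-A)$ with $\Psi(w\xi_1^q,\dots,w\xi_s^q)\ne0$.*

*Proof.* Choose $j_1$ and an admissible $w_*$ which lies in $H^0(jB-A)$ for all $j_1\le j<j_1+j_0$. An admissible section of $j_1B$ vanishing to high order at every cusp will do. Write $q=j+(a+a_0)j_0$ with $j$ in this range.

For $w\in H^0((a+a_0)j_0B)$, the expression $\Psi(w_*w\xi_1^q,\dots,w_*w\xi_s^q)$ is the value at $w^{\otimes s}$ of a linear form on the tensor power. Suppose that it vanishes for all admissible $w$. By Lemma 2.4, this linear form vanishes at $\gamma y^{\otimes s}$ for every $y\in H^0(aj_0B)$.

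View $\Psi$ as an element of $H^0(K_{Z'}+A)^{\otimes s}$, and put $E_j=(j+a_0j_0)B$. Then $\gamma w_*^{\otimes s}\Psi$ is a non-zero multilinear form on $V'(E_j)^s$. It vanishes at $(y\xi_1^q,\dots,y\xi_s^q)$ for all $y\in H^0(qB-E_j)$. There are only finitely many $E_j$, so for large $q$ this contradicts Lemma 1.3 (ii). ∎

The map $\varphi$ may twist Kummer pairs by line bundles over which we have no control. The next lemma deals with this. Its proof uses a Fourier estimate of the kind found in [CDG], and the Cauchy–Schwarz decoupling familiar from Littlewood–Offord theory.

**Lemma 2.6.** *Let $J$ be an abelian variety over $\mathbb F$, and let $\Theta\subset J$ be a closed subset with $0\notin\Theta$. Let $\lambda:\Lambda\otimes\mathbb Z_{(p)}\to J(\mathbb F)$ be a homomorphism which is trivial on $\Lambda$. Let $q>1$, and let $S\subset\Lambda$ be a non-empty finite set whose differences generate a subgroup of $p$-power index. Then there are $r\ge1$ and $\delta_i\in\Lambda\otimes\mathbb Z_{(p)}$, $i\in\mathbb Z/r$, such that for all $i$*
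$$q\delta_i-\delta_{i+1}\in S,\qquad\lambda(\delta_i)\notin\Theta.$$

*Proof.* Choose $\Delta_i\in S$, $i\in\mathbb Z/r$, independently and uniformly at random, and put
$$\delta_i=\frac1{q^r-1}\sum_{j=0}^{r-1}q^{r-1-j}\Delta_{i+j}.$$
Then $q\delta_i-\delta_{i+1}=\Delta_i$, so $\lambda(\delta_i)=q^i\lambda(\delta_0)$. These points all have the same distribution. They lie in the group $\Gamma_r=\lambda(\Lambda/(q^r-1))$, which has order prime to $p$ and is generated by the $\tau_e=\lambda(e/(q^r-1))$ for $e\in S-S$.

Fix a projective embedding of $J$. The degree of a closed subset means the sum of the degrees of its components. Let $\beta$ be the least integer with the following property: for some constant $c$ and infinitely many $r$, there is a closed subgroup $H_r$ of dimension $\beta$ and degree $\le c$ with $[\Gamma_r:\Gamma_r\cap H_r]\le r^c$. We may take $H_r$ connected. Call a function of $r$ negligible if it is smaller than any given negative power of $r$ for large $r$.

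*Step 1. For large such $r$, we have $\Pr(\lambda(\delta_0)\in H_r)\ge\frac12r^{-c}$.*

Let $\chi$ be a non-trivial character of $\Gamma_r/(\Gamma_r\cap H_r)$. For some $e$ we have $\chi(\tau_e)=\exp(2\pi i\theta)\ne1$. The distance from $q^j\theta$ to $\mathbb Z$ is always at least $r^{-c}$, and it is multiplied by $q$ at the next step whenever it is less than $1/2q$. It is therefore at least $1/2q$ for $\gg r/\log r$ indices $j<r$.

The expectation of $\chi(\lambda(\delta_0))$ is a product of $r$ factors, and the factors at these indices have absolute value bounded away from $1$. So the expectation is negligible, uniformly in $\chi$. Fourier inversion gives the assertion.

*Step 2. Fix $c',\epsilon>0$. Let $s$ be the sum of at least $\epsilon r$ consecutive terms of the sum defining $\lambda(\delta_0)$. Then $\Pr(s\in Y)$ is negligible, uniformly for closed $Y\subset J$ of dimension $<\beta$ and degree $\le c'$.*

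First let $Y$ be a coset of a closed subgroup $H$. By the minimality of $\beta$, some $\tau_e$ has order $>q^l$ modulo $H$, where $l/\log r\to\infty$. We may assume $l\le\epsilon r$. Write $e=\Delta-\Delta'$ with $\Delta,\Delta'\in S$, and take $l$ consecutive indices occurring in $s$.

Condition on which of these indices have $\Delta_j\in\{\Delta,\Delta'\}$, and on all the remaining $\Delta_j$. Two distinct remaining choices change $s$ by $q^am\tau_e$ with $0<|m|<q^l$. So at most one of them gives $s\in Y$. Hence $\Pr(s\in Y)\le(1-1/\#S)^l$, which is negligible.

In general we use induction on $\dim Y$, and we may assume $Y$ irreducible. Split $s$ into halves $s_1+s_2$, and let $\tilde s_1$ be an independent copy of $s_1$. By the Cauchy–Schwarz inequality,
$$\Pr(s\in Y)^2\le\Pr\big(s_2\in(Y-s_1)\cap(Y-\tilde s_1)\big).$$
The stabiliser of $Y$ is an intersection of translates of $Y$, so it has dimension $<\beta$ and bounded degree. By the first case, it contains $s_1-\tilde s_1$ with negligible probability. Otherwise the displayed intersection has smaller dimension and bounded degree, and the induction hypothesis applies.

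Now $\Theta\cap H_r$ has dimension $<\beta$ and bounded degree. By Step 2, the probability that it contains one of the $r$ points $\lambda(\delta_i)$ is negligible. By Step 1, all these points lie in $H_r$ with probability at least $\frac12r^{-c}$. The lemma follows. ∎

*Proof of Theorem 2.3.* Let $\xi_1,\dots,\xi_h$ be a basis of the image of $V'(A)$ in $V'(B)$. For each element $e$ of a basis of $\Lambda$, choose admissible $a_1,a_2\in H^0(jB)$ with $\operatorname{div}(a_2/a_1)=e$, for a suitable $j$. By Lemma 1.3 (i), the $2h$ classes $a_i\xi_l^{q_1}\in V'((q_1-j)B)$ are independent for large $q_1$.

Apply Lemma 2.5 to these classes, with $\Psi$ a product of two determinants. For large $q_2$ we obtain an admissible $w$ such that both maps
$$V'(A)\to V'(A),\qquad\xi\mapsto wa_i^{q_2}\xi^q,\qquad q=q_0q_1q_2,$$
are bijective. We can use the same $q_1,q_2$ for all $e$. Let $S\subset\Lambda$ be the set of divisors of all these functions $wa_i^{q_2}$. Its differences generate a group containing $q_2\Lambda$, and
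$$\Delta+q_1q_2B\ge A\qquad(\Delta\in S).\tag{1}$$

Let $\Theta\subset\operatorname{Pic}^0Z'$ be the closed set of those $L'$ for which one of the corresponding maps $H^1(L'(-A))\to H^1(L'^q(-A))$ is not bijective. It does not contain $0$.

The group $\pi^*\operatorname{Pic}^0X$ is divisible. So the homomorphism $\Delta\mapsto\mathcal O_Z(-\Delta)$ from $\Lambda$ to this group extends to a homomorphism $\delta\mapsto L_\delta$ on $\Lambda\otimes\mathbb Z_{(p)}$. The $(L_\delta,\delta)$ are Kummer pairs. Let $(\lambda(\delta),\delta)$ be the corresponding pairs on $Z'$. Then $\lambda$ is a homomorphism which is trivial on $\Lambda$.

Take $\delta_0,\dots,\delta_{r-1}$ from Lemma 2.6. By (1) we have $\delta_0+A\ge0$, so Lemma 2.2 applies to $(L_{\delta_0},\delta_0)$ with $Q=q^r$. On $H^1$, the map $\Phi$ is the composite of the $q$-linear maps
$$H^1(L_{\delta_i}(-A))\to H^1(L_{\delta_{i+1}}(-A)),\qquad L_{\delta_{i+1}}\simeq L_{\delta_i}^q(q\delta_i-\delta_{i+1}).$$
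The corresponding maps on $Z'$ are bijective, since $\lambda(\delta_i)\notin\Theta$. Hence $\Phi$ is bijective. By (1), its first factor passes through $H^1(L_{\delta_0}^{q_0}(-B))$. This proves the required injectivity for one $L$, and injectivity is an open condition. ∎

## §3. Curves with a Given Tame Fundamental Group

**Definition 3.1.** An affine curve $U=X-D$ of genus $g$ is **small** if there are an integer $d$, an even power $q$ of $p$ with $\sqrt q\ge5000\,p\,d^3(g+d)$, and a non-constant $f:X\to\mathbb P^1$ of degree at most $d$, such that $f^{-1}(\mathbb P^1(\mathbb F_q))\subset D$.

**Theorem 3.2.** *Let $U$ be small, and let $U'$ have the same type, over any algebraically closed field of characteristic $p$. There is an open continuous homomorphism $\pi_1^t(U)\to\pi_1^t(U')$ if and only if $[U']$ lies in the closure of $[U]$.*

We deduce this from the following more precise result, applied to a cover of $U$.

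**Theorem 3.3.** *Let $U$, $U'$ and $\varphi$ be as in §2, with $k$ uncountable. Let $f:X\to\mathbb P^1$ have degree $d$ and a zero of order prime to $p$. Suppose that*
$$f^{-1}(\{0,\infty\}\cup\mu_{tm})\subset D$$
*for integers $t\ge11pd(g+1)$ and $m\ge70pd^2$ prime to $p$. Then:*

(i) *There is a function $f'$ on $X'$ with the same cuspidal divisor as $f$.*

(ii) *Every sufficiently large subfield $K\subset k$, finitely generated over $\mathbb F$, has a discrete valuation ring $\mathcal O\supset\mathbb F$, with residue field $\kappa$, such that the normalisation of the $f$-line $\mathbb P^1_{\mathcal O}$ in $K(X)$ is smooth with special fibre $X'_\kappa$, and $f$ reduces to $f'$.*

Here we fix a model of $X$ over a finitely generated subfield of $k$. Before giving the proofs we draw three consequences of Theorem 3.2.

**Corollary 3.4.** *Let $U$ be small. A hyperbolic curve $U'$ in characteristic $p$ with $\pi_1^t(U')\simeq\pi_1^t(U)$ has the same type and the same moduli point as $U$.*

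*Proof.* The tame fundamental group determines the type ([T2], Theorem 0.1). So $[U']$ is a specialisation of $[U]$. It remains to show that $U'$ is small, for then we may exchange the two curves.

Realise the specialisation by a smooth curve with disjoint marked sections over a discrete valuation ring, with $f$ defined on the generic fibre. For $a\in\mathbb F_q$, the function $f-a$ takes the value $1$ on a marked section disjoint from its horizontal divisor. Its divisor therefore has no vertical part. Hence $f$ reduces to a function of the same degree, whose fibres over $\mathbb P^1(\mathbb F_q)$ consist of marked points. ∎

**Corollary 3.5.** *Theorem D holds.*

*Proof.* Put $d=g+1$, and take the least $q$ allowed by Definition 3.1. Given a closed point $x$, choose $f$ of degree at most $d$ with $f(x)\notin\mathbb P^1(\mathbb F_q)$. The set $f^{-1}(\mathbb P^1(\mathbb F_q))$ has at most $(q+1)(g+1)$ points, and every non-empty open subset of its complement is small. ∎

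**Corollary 3.6.** *Let $\mathcal S\subset\mathcal M_{g,[n]}$ be a closed set of points of small curves, and let $x\notin\mathcal S$. Some finite group is a quotient of the tame fundamental group at $x$, but of none of those at points of $\mathcal S$.*

*Proof.* Let $y$ be a generic point of $\mathcal S$. If every finite quotient at $x$ occurred at $y$, an inverse limit of non-empty finite sets would give a surjection contradicting Theorem 3.2. So some finite quotient at $x$ does not occur at $y$. Take a finite quotient at $x$ dominating those obtained for the finitely many $y$. ∎

## §4. Proof of the Main Theorems

### Proof of Theorem 3.3

The function $f$ is separable, and has fewer than $2g+2d$ branch values. Put
$$t_0=t-2g-2d,\qquad b=2g-2+p(2g+2)\le3p(g+1).$$
The hypothesis gives $t_0>3db$ and $2g+2d\le t$.

Choose one point in each unramified fibre of $f$ over $\mu_t$, and call the resulting set $\Sigma$. Thus $t_0\le\#\Sigma\le t$. Choose distinct $a_{ij}\in\mu_m-\{1\}$, for $i=1,2$ and $0<|j|<p$, and put
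$$v_i=\prod_j\Big(\frac{f^t-a_{ij}}{1-a_{ij}}\Big)^j.$$
Let $(u_1,u_2)$ be either $(v_1,v_2)$ or $(f^tv_1,v_2)$. In both cases:

- the divisors of $u_1$ and $u_2$ have disjoint cuspidal supports $P_1$ and $P_2$, with at most $4(p-1)td+2d$ points in all;
- for each $j$ with $0<|j|<p$, the function $u_i$ has order $j$ at $t_0$ or more points;
- $u_i=1$ on $\Sigma$.

Let $M$ be $2g+2$ times a cusp lying outside $\Sigma$ and outside all these supports.

For $N\equiv1\pmod p$, let $\pi:Z\to X$ be the $\mu_N^2$-cover $z_1^N=u_1$, $z_2^N=u_2$. On $Z'$ choose a non-zero function $z_i'$ which transforms by the same character as $z_i$. By Theorem 2.1 and weak approximation, we may assume
$$\operatorname{div}z_i'=\operatorname{div}z_i+\pi^*E_i,$$
where $E_i$ has degree $0$ and avoids the cusps of $X'$.

For $r=(r_1,r_2)\in\mathbb Z_{\ge0}^2$, and a degree $0$ divisor $E_0$ on $X$ which avoids the cusps, put
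$$\mathcal W_r=\bigoplus_{0\le j_i\le r_i}z_1^{pj_1}z_2^{pj_2}\,W(M+E_0),\qquad
\mathcal W'_r=\bigoplus_{0\le j_i\le r_i}z_1'^{\,pj_1}z_2'^{\,pj_2}\,W'(M+j_1E_1+j_2E_2).$$
Here $W(\cdot)$ and $W'(\cdot)$ are the spaces of Lemma 1.2 on $X$ and $X'$. A non-zero element of any of them has at most $b$ zeros in $\Sigma$.

**Proposition 4.1.** *Let $N$ be large in terms of $r$, and let $\Omega\subset\pi^{-1}(\Sigma)$. Suppose that no non-zero element of $\mathcal W'_r$ vanishes on $\Omega$. Then the same holds for $\mathcal W_r$, for all $E_0$ whose class lies in a certain non-empty open subset of $\operatorname{Pic}^0X$.*

*Proof.* For $x\in P_i$, let $\nu_x=\operatorname{ord}_xu_i$, and let $e_x$ be the ramification index of $\pi$. Let $\epsilon_x$ be the least number satisfying
$$\epsilon_x\ge\max(0,-\nu_xpr_i/N),\qquad e_x(1-\epsilon_x)=1+pa_x\ \text{ for some }a_x\in\mathbb Z.$$
Then $\epsilon_x\to0$ as $N\to\infty$. Also $\epsilon_x=0$ if $\nu_x=1$, and $\epsilon_x=pr_i/N$ if $\nu_x=-1$. We assume $\sum\epsilon_x<1$, and put
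$$A_0=\sum_{x\in P_1\cup P_2}a_x\,\pi^{-1}(x)_{\rm red}-\pi^*M.$$

*Step 1. The space of exact differentials on $Z'$ with divisor $\ge pA_0$ is $\mathcal W'_r$.*

This space is a sum of eigenspaces for $\mu_N^2$. So consider $\eta=z_1'^{\,j_1}z_2'^{\,j_2}\omega$, where $0\le j_i<N$ and $\omega\ne0$ is a differential on $X'$. At a point above $x\in P_i$ we have
$$\operatorname{ord}\eta+1=e_x(\operatorname{ord}_x\omega+1+\nu_xj_i/N).\tag{2}$$
The condition there is thus $\operatorname{ord}_x\omega\ge-\lfloor\epsilon_x+\nu_xj_i/N\rfloor$. Hence $\omega$ is a section of a line bundle of degree $b+s_1+s_2$, where
$$s_i=\sum_{x\in P_i}\lfloor\epsilon_x+\nu_xj_i/N\rfloor=\sum_{x\in P_i}\epsilon_x-\sum_{x\in P_i}\{\epsilon_x+\nu_xj_i/N\}\le0.$$

If $j_i>pr_i$, a point with $\nu_x=1$ and a point with $\nu_x=-1$ together contribute at least $1$ to the sum of fractional parts. Then $s_i\le-t_0<-b$, which is impossible. So $j_i\le pr_i$, and for large $N$ all the integer parts vanish.

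Suppose that $p\nmid j_i$. There are at least $t_0>b$ points $x\in P_i$ with $\nu_xj_i\equiv-1\pmod p$. By (2) and the exactness of $\eta$, the form $\omega$ vanishes at all of them. This is again impossible.

So $p$ divides $j_1$ and $j_2$. Then $\eta$ is exact if and only if $\omega$ is, which proves Step 1. The same computation on $Z$, with $M+E_0$ in place of $M$, gives $\mathcal W_r$.

*Step 2. Translation into Frobenius maps.* Put
$$A=A_0+\pi^*\Sigma,\qquad B_0=pA_0+\pi^*\Sigma.$$
Then $A=\lceil(B_0+\Omega)/p\rceil$. By Lemma 1.1 and Step 1, the hypothesis says that the $p$-th power map $V'(A)\to V'(B_0+\Omega)$ is injective. The conclusion says that its twist on $Z$ by $\pi^*\mathcal O(E_0)$ is injective.

The Hurwitz formula gives
$$p\deg A_0=2g_Z-2-N^2\Big(b+\sum\epsilon_x\Big).$$
Consequently $\deg B_0>2g_Z-2$, and
$$h=\dim V(A)\le2g_Z-2+N^2t\le N^2\big(2g+4(p-1)td+2d+t\big)\le4ptdN^2.$$

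Let $T$ be the cover of the $f$-line given by $z_i^N=u_i$. It is defined over $\mathbb F$. Let $C$ be the set of its points over those elements of $\mu_{tm}$ above which both $X$ and $T$ are étale. Then
$$\#C\ge(m-4p)tN^2\ge60pd^2tN^2\ge5(d+2)h.$$

*Step 3. Passage to a special divisor.* Put $\Sigma^*=f^{-1}f(\Sigma)-\Sigma$. Since $f$ is injective on $\Sigma$, we have
$$\psi^*\psi(\Omega)-\pi^*\Sigma^*=\Omega-E,$$
with $E\ge0$ disjoint from $\Omega$. The divisor $B_0$ is Galois invariant. Hence $B=q_1B_0+\Omega-E$ is special, and $B\le q_1(B_0+\Omega)$.

For large $q_1$, the $q_1$-th power map $V'(B_0+\Omega)\to V'(B)$ is injective. Indeed, it is bijective on the subspaces coming from the fibres at $\Omega$. On the quotients it induces $V'(B_0)\to V'(q_1B_0-E)$, which is injective by Lemma 1.3 (i).

Theorem 2.3 now applies to $A$, $B$ and $q_0=pq_1$. For general $E_0$ the twisted composite on $Z$ is injective, and hence so is its first factor. ∎

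Proposition 4.1 involves countably many choices of data, and $k$ is uncountable. We fix one $E_0$ which works for all of them, and put
$$W=W(M+E_0),\qquad W'=W'(M),\qquad s=\dim W=\dim W'.$$

**Lemma 4.2.** *For large $N$ we can choose $z_i'$ so that $E_i=0$ and $z_i'=z_i$ on $\pi^{-1}(\Sigma)$.*

*Proof.* We treat $i=1$. Take $r=(1,0)$, and let $\Omega$ be the set of cusps above $\Sigma$ at which $z_1=z_2=1$. Let $\mathcal K\subset\mathcal W'_r$ be the subspace of elements vanishing on $\Omega$.

We claim that $\dim\mathcal K\ge s$. No non-zero element of $\mathcal W'_r$ vanishes on all of $\pi^{-1}(\Sigma)$. So if the claim failed, adding fewer than $s$ points to $\Omega$ would make the hypothesis of Proposition 4.1 hold. But some non-zero element of $(1-z_1^p)W$ would vanish on the enlarged set. This proves the claim.

Write the elements of $\mathcal K$ as $\omega_0-z_1'^{\,p}\omega_1$. For a non-zero element both $\omega_0$ and $\omega_1$ are non-zero. For two such elements, $\omega_0\tilde\omega_1-\tilde\omega_0\omega_1$ vanishes on $\Sigma$, so it is zero because $\#\Sigma>2b$. Thus $a=\omega_1/\omega_0$ is independent of the element. Comparing dimensions gives
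$$aW'(M)=W'(M+E_1).$$

By Lemma 1.2 (ii), $\operatorname{div}a=-pE_1$, and multiplication by $a$ preserves the exact differentials. These form a space of dimension $p-1$ over $\mathbb F(X')^p$, so $a$ is a $p$-th power.

Replace $z_1'$ by $a^{1/p}z_1'$. Then $E_1=0$ and $\mathcal K=(1-z_1'^{\,p})W'$. Since $W'$ has no base point, $z_1'=1$ on $\Omega$. Equivariance gives $z_1'=z_1$ on $\pi^{-1}(\Sigma)$. ∎

Take $N$ divisible by $t$, and apply Lemma 4.2 to roots $z$ of $v_1$ and $\hat z$ of $f^tv_1$. We have $f=\zeta(\hat z/z)^{N/t}$ for some $\zeta\in\mathbb F^\times$. The function $f'=\zeta(\hat z'/z')^{N/t}$ is Galois invariant, so it is a function on $X'$. It satisfies
$$\operatorname{div}f'=\operatorname{div}f,\qquad f'=f\ \text{ on }\Sigma.\tag{3}$$
In particular $f'$ is separable of degree $d$. This proves (i).

**Proposition 4.3.** *Consider a finite system of conditions on unknown differentials $\omega_1,\dots,\omega_l$. Suppose that it consists of homogeneous linear equations with coefficients in $\mathbb F$, and of conditions that $\omega_i$ vanish on a subset $\Sigma_i\subset\Sigma$. If it has only the zero solution in $W'$, then it has only the zero solution in $W$.*

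*Proof.* By introducing duplicate unknowns, we may assume that $l\ge2$ and that each unknown occurs in an equation. The equations then read $\sum\omega_i\otimes G_i=0$, with non-zero vectors $G_i\in\mathbb F^{r_2+1}$. After a general change of basis we may regard each $G_i$ as a polynomial of degree $r_2$ with distinct non-zero roots.

Put $r_1=l-2$. Choose distinct $\alpha_1,\dots,\alpha_l\in\mathbb F^\times$, and choose $\beta_0\in\mathbb F^\times$ which is a root of no $G_i$. Take a large $N\equiv1\pmod p$ such that $\mu_N$ contains all these numbers and all roots of the $G_i$.

By Lemma 4.2, $\mathcal W_r$ and $\mathcal W_r'$ are the spaces of polynomials $H(y_1,y_2)$ of bidegree at most $r$ with coefficients in $W$ and $W'$, respectively. Here $y_i$ stands for $z_i^p$ or $z_i'^{\,p}$. On both curves these coordinates give the same identification $\pi^{-1}(\Sigma)=\Sigma\times\mu_N^2$. Let $\Omega$ consist of the points
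$$(x,\alpha_i,\beta)\quad(x\in\Sigma,\ G_i(\beta)=0),\qquad(x,\alpha_i,\beta_0)\quad(x\in\Sigma_i).$$

Put $c_i=\prod_{j\ne i}(\alpha_i-\alpha_j)^{-1}$. Vanishing at the points of the first kind means that $c_iH(\alpha_i,y_2)=\omega_iG_i(y_2)$ for some differentials $\omega_i$. Vanishing at those of the second kind then means that $\omega_i$ vanishes on $\Sigma_i$.

By Lagrange interpolation, the polynomials $H(\alpha_i,y_2)$ determine $H$, and their only constraint is $\sum c_iH(\alpha_i,y_2)=0$. So on each curve the polynomials vanishing on $\Omega$ correspond bijectively to the solutions of the system. Now apply Proposition 4.1. ∎

We next encode polynomial relations by such systems, in the manner of von Staudt.

Choose $x_1,\dots,x_s\in\Sigma$ imposing independent conditions on $W'$. By Proposition 4.3 they do so on $W$. Let $\eta_i\in W$ and $\eta_i'\in W'$ span the lines of forms vanishing at all $x_j$ with $j\ne i$.

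Let $\Sigma^\circ\subset\Sigma$ be the set where $\eta_1'\ne0$. Then $\#\Sigma^\circ\ge t_0-b>2db$. For each $i$ choose $o_i\in\Sigma^\circ$ with $\eta_i'(o_i)\ne0$. Proposition 4.3 shows that $\eta_1$ has no zero on $\Sigma^\circ$ and that $\eta_i(o_i)\ne0$. Rescale the forms so that
$$\rho_i=\eta_i/\eta_1,\qquad\rho_i'=\eta_i'/\eta_1'$$
both take the value $1$ at $o_i$.

**Lemma 4.4.** *There is an $\mathbb F$-algebra homomorphism*
$$\mathbb F[\rho_i(x):1\le i\le s,\ x\in\Sigma^\circ]\to\mathbb F,\qquad\rho_i(x)\mapsto\rho_i'(x).$$

*Proof.* Membership of the line spanned by $\eta_i$ is a vanishing condition. Given an unknown $\omega$ in the line of $\eta_1$, introduce unknowns $\tilde\omega$ in the line of $\eta_i$ and $\hat\omega$ in the line of $\eta_1$. Require $\omega-\tilde\omega$ to vanish at $o_i$ and $\hat\omega-\tilde\omega$ to vanish at $x$, using extra unknowns for these differences. These conditions have a unique solution, in which $\hat\omega=\rho_i(x)\omega$. In $W'$ they give $\hat\omega=\rho_i'(x)\omega$.

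By iteration, any monomial in the $\rho_i(x)$ times $\omega$ can be represented by an unknown. Given a polynomial $P$ over $\mathbb F$, one further linear equation imposes $P(\rho_i(x))\,\omega=0$. The resulting system has a non-zero solution in $W$ exactly when $P(\rho_i(x))=0$, and in $W'$ exactly when $P(\rho_i'(x))=0$. By Proposition 4.3, the first equality implies the second. ∎

Let $K$ be large enough that $X$, the cusps, $f$ and the $\rho_i$ are defined over it, and that $K\ne\mathbb F$. Choose a discrete valuation ring $\mathcal O$ of $K$ dominating the local ring at the kernel of the homomorphism of Lemma 4.4. Thus $\rho_i(x)\in\mathcal O$ reduces to $\rho_i'(x)$.

By Lemma 1.2 (iii) and the separability of $f'$, the functions $f'$ and $\rho_i'$ generate $\mathbb F(X')$. So some $\mathbb F$-linear combination $\rho'$ of the $\rho_i'$ generates $\mathbb F(X')$ over $\mathbb F(f')$. Let $\rho$ be the same combination of the $\rho_i$. Both functions have degree at most $b$.

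There is a relation $P(f,\rho)=0$ of degree at most $b$ in $f$ and at most $d$ in $\rho$. Scale it to have coefficients in $\mathcal O$ and non-zero reduction $\bar P$. By (3), the function $\bar P(f',\rho')$ vanishes on $\Sigma^\circ$. It has at most $2db$ poles, so it is zero.

Hence $\bar P$ is, up to a factor in $\kappa(f')^\times$, the minimal polynomial of $\rho'$, which is separable of degree $d$. The Gauss valuation of $K(f)$ therefore has a unique extension to $K(X)$. This extension is unramified, with residue field $\kappa(X')$.

Let $\mathcal X$ be the normalisation of $\mathbb P^1_{\mathcal O}$ in $K(X)$. Its special fibre is irreducible and generically reduced. By normality it is integral, and its normalisation is $X'_\kappa$. By flatness its Euler characteristic is $1-g$, which is also that of $X'_\kappa$. So the special fibre equals $X'_\kappa$, and $\mathcal X$ is smooth. This proves Theorem 3.3. ∎

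### Proof of Theorem 3.2

One implication is Grothendieck's specialisation theorem. For the other, it suffices to show that every closed point in the closure of $[U']$ lies in the closure of $[U]$. Composing with a specialisation homomorphism, we may therefore assume that $U'$ is defined over $\mathbb F$. We may also assume $k$ uncountable.

Let $f$ and $q$ be as in Definition 3.1. After extracting $p$-th roots and subtracting an element of $\mathbb F_q$, we may assume that $f$ has only simple zeros. We may take $d=\deg f$.

To keep track of all the cusps, we make them branch points of a cover. Choose a prime $l_0>n$, and let $X_0\to X$ be the cyclic cover $f_0^{l_0}=f$. Note that $l_0>d$ and $l_0\ne p$. Let $D_0\subset X_0$ consist of one point above each point of $D$.

By Bertrand's postulate there is a prime $l_1\ne p$ with $2d<l_1\le8d$. Choose a cyclic cover $X_1'\to X_0'$ of degree $l_1$ branched exactly along $D_0$, and let $X_1\to X_0$ be the corresponding cover. The function $f_0$ has degree $d_1=l_1d$ on $X_1$, and its zeros have order prime to $p$. By the Hurwitz formula, the genus $g_1$ of $X_1$ satisfies
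$$g_1+1\le l_0l_1(g+d).$$

Put $t=l_0(\sqrt q+1)$ and $m=\sqrt q-1$. The set $f_0^{-1}(\{0,\infty\}\cup\mu_{tm})$ consists of cusps. The bound on $q$ gives
$$t\ge704\,p\,d^3l_0(g+d)\ge11pd_1(g_1+1),\qquad m\ge4480\,p\,d^4\ge70pd_1^2.$$
So Theorem 3.3 applies to $X_1$ and $f_0$. We take $K$ large enough for all the covers and cusps to be defined over it. We obtain $f_0'$, $\mathcal O$ and a smooth model $\mathcal X_1$ with special fibre $X'_{1,\kappa}$.

The divisor of $f_0'$ is invariant under $\operatorname{Gal}(X_1'/X_0')$, so $f_0'$ is an eigenfunction of this group. The group fixes a cusp at which $f_0'$ is finite and non-zero. Hence it fixes $f_0'$.

The group $\operatorname{Gal}(X_1/X_0)$ also acts on the special fibre over the $f_0'$-line. It acts faithfully, since the Gauss valuation is unramified. The automorphism group of the special fibre over this line has order at most $l_1d<l_1^2$, so it contains at most one subgroup of order $l_1$. The two groups therefore coincide.

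Thus $\mathcal X_0=\mathcal X_1/\operatorname{Gal}(X_1/X_0)$ is a smooth model of $X_0$ with special fibre $X'_{0,\kappa}$. The fixed locus of this tame action is finite étale over $\mathcal O$. Hence $D_0\subset X_0$ specialises bijectively onto $D_0\subset X_0'$.

The scheme $\mathcal X_0$ is the normalisation of the $f$-line over $\mathcal O$ in $K(X_0)$, so $\operatorname{Gal}(X_0/X)$ acts on it. This group acts faithfully on the special fibre, because it multiplies $f_0'$ by roots of unity of order $l_0$. Both it and $\operatorname{Gal}(X_0'/X')$ fix $(f_0')^{l_0}$, which has degree $l_0d<l_0^2$. As before, the two groups coincide.

The quotient of $\mathcal X_0$ is therefore a smooth model of $X$ with special fibre $X'_\kappa$, in which $D$ specialises onto $D'$. Both sets have $n$ points. So $[U']$ lies in the closure of $[U]$. ∎

## References

[CDG] Chung, F., Diaconis, P., Graham, R., Random walks arising in random number generation, Ann. Probab. 15 (1987), 1148–1165.

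[HYZ] Hu, Z., Yang, Y., Zong, R., Topological structures of moduli spaces of curves and anabelian geometry in positive characteristic, arXiv:2301.04864.

[L] Langer, A., Semistable sheaves in positive characteristic, Ann. of Math. 159 (2004), 251–276.

[R] Raynaud, M., Sections des fibrés vectoriels sur une courbe, Bull. Soc. Math. France 110 (1982), 103–125.

[Sa] Sarashina, A., Reconstruction of one-punctured elliptic curves in positive characteristic by their geometric fundamental groups, Manuscripta Math. 163 (2020).

[SGA1] Grothendieck, A., Revêtements étales et groupe fondamental, Lecture Notes in Math. 224, Springer, 1971.

[ST] Saïdi, M., Tamagawa, A., Variation of fundamental groups of curves in positive characteristic, arXiv:1510.06867.

[T1] Tamagawa, A., Fundamental groups and geometry of curves in positive characteristic, in Arithmetic fundamental groups and noncommutative algebra, Proc. Sympos. Pure Math. 70, Amer. Math. Soc., 2002.

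[T2] Tamagawa, A., On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$, in Galois groups and fundamental groups, MSRI Publ. 41, Cambridge University Press, 2003, 47–105.

[T3] Tamagawa, A., Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups, J. Algebraic Geom. 13 (2004), 675–724.

[Y1] Yang, Y., Moduli spaces of fundamental groups of curves in positive characteristic I, arXiv:2010.01806.

[Y2] Yang, Y., Maximums of generalized Hasse–Witt invariants and their applications to anabelian geometry, arXiv:2103.01073.
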